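# Varieties with a holomorphic symplectic form: LLV algebras and finiteness of Fourier–Mukai partners

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $X$ be a smooth projective variety over $\mathbb C$. A smooth projective variety $Y$ is a *Fourier–Mukai partner* of $X$ if there is a $\mathbb C$-linear exact equivalence $D^b(X)\simeq D^b(Y)$. Mukai [Muk81] found the first nontrivial example, an abelian variety and its dual, and it has been a basic problem ever since to determine how many partners a variety can have. Anel and Toën [AnT09] showed that there are at most countably many. The following was proposed by Kawamata.

**Conjecture 1.1** (Kawamata [Kaw02]). *A smooth projective variety has only finitely many Fourier–Mukai partners, up to isomorphism.*

In this generality the conjecture fails, since Lesieutre [Les15] found rational threefolds with infinitely many partners. His examples leave open the case of trivial canonical bundle. The known positive results include the following.

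1. If $\omega_X$ is ample or anti-ample, then $X$ is its only partner [BO01].
2. The conjecture holds for surfaces [BM01, Kaw02].
3. It holds for abelian varieties [Orl02, Fav12].
4. A hyperkähler variety of $K3^{[n]}$-type has only finitely many partners of $K3^{[n]}$-type, by Beckmann [Bec23, Theorem 9.4]. Yang [Yan25] has carried out a similar analysis for generalized Kummer type.

The results in (4) use an explicit lattice attached to a known deformation type, and they only count partners of that type. They give no information on other hyperkähler varieties, or on étale quotients of products of abelian and hyperkähler varieties.

### Main results

We prove Kawamata's conjecture for all of these varieties that carry a symplectic form.

**Theorem 1.2.** *A smooth projective variety over $\mathbb C$ admitting a holomorphic symplectic form has only finitely many Fourier–Mukai partners, up to isomorphism.*

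In particular, this holds for every hyperkähler variety, whatever its deformation type or second Betti number. No condition is imposed on the partners.

The proof has two halves. The *intersection lattice* $N(Y)$ of a variety $Y$ of dimension $2n$ is the group $H^2(Y;\mathbb Z)/\text{torsion}$, together with its Hodge structure and the polynomial $F(x)=\int_Y x^{2n}$.

**Theorem 1.3.** *Let $X$ admit a holomorphic symplectic form. Then so does every Fourier–Mukai partner $Y$ of $X$, and the lattices $N(Y)$ fall into finitely many isomorphism classes.*

**Theorem 1.4.** *Up to isomorphism, only finitely many smooth projective varieties admitting a holomorphic symplectic form have a given intersection lattice.*

The first assertion of Theorem 1.3 was recently obtained by Abuaf [Abu26]; Section 3 contains a different, short proof. For hyperkähler varieties with $b_2\ge5$, Theorem 1.4 can be assembled from Huybrechts' finiteness theorem [Huy03], the global Torelli theorem, and the bound of Amerik and Verbitsky on the walls of the Kähler cone [AV20]. Our proof covers the remaining cases and does not use that bound. In Section 7 we deduce Conjecture 1.1 for Enriques manifolds.

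We now outline the argument. By a theorem of Taelman [Tae23], an equivalence identifies the Looijenga–Lunts–Verbitsky (LLV) algebras of $X$ and $Y$. The degree filtration on the cohomology of $Y$ therefore defines a rational parabolic subgroup, or cusp, of an algebraic group that depends only on $X$. For K3 surfaces, the relation between partners and cusps is due to Ma [Ma09]. In Section 4 we recover $N(Y)$ from this cusp and topological K-theory, so Theorem 1.3 follows from the finiteness of cusps modulo an arithmetic group.

For Theorem 1.4 we construct, in Section 5, an ample class on $Y$ that lies in a finite subset of $N(Y)$, up to automorphisms of $N(Y)$. The main point is that all walls of the ample cone of a hyperkähler factor are orthogonal to one *transcendental* integral class $t$. On a deformation, $t$ becomes a polarization, and the walls become divisors missed by an algebraic period map. This bounds them. Section 6 concludes with the local Torelli theorem.

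## 2. Preliminaries

Varieties are smooth, connected and projective over $\mathbb C$, unless stated otherwise. A variety is *symplectic* if it admits an everywhere nondegenerate holomorphic $2$-form. *Hyperkähler* means irreducible symplectic, and includes K3 surfaces. For $Z$ hyperkähler of dimension $2m$, we write $q_Z$ for the primitive integral Beauville–Bogomolov–Fujiki form. Thus $\int_Zx^{2m}=c_Z\,q_Z(x)^m$ with $c_Z>0$.

### 2.1 The Beauville–Bogomolov decomposition

**Setup 2.1.** Let $Y$ be a symplectic variety of dimension $2n>0$. By [Bea83a, Bea83b] we can write $Y=(A\times Z)/G$, where $A$ is an abelian variety, $Z$ is a product of hyperkähler varieties, and $G$ is a finite group acting freely. The action is the product of an action on $A$ and an action on $Z$ that permutes the factors. We fix one such presentation for each $Y$.

Choose one factor in each $G$-orbit, and call these $Z_1,\dots,Z_r$. Let $2m_i$ be the dimension of $Z_i$, let $G_i$ be its stabilizer, and let $k_i=[G:G_i]$. The Künneth formula gives a decomposition of Hodge structures
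$$H^2(Y;\mathbb Q)=N_0\oplus N_1\oplus\dots\oplus N_r,\qquad N_0=H^2(A;\mathbb Q)^G,\qquad N_i\cong H^2(Z_i;\mathbb Q)^{G_i}\quad(i\geq1).$$
The last isomorphism is restriction to $Z_i$, so it sends integral classes to integral classes.

The pullback of a symplectic form on $Y$ is a sum of symplectic forms on $A$ and on the factors of $Z$, and $G$ permutes the latter. Hence, for $i\ge1$, the space $N_{i,\mathbb C}$ contains $H^{2,0}(Z_i)$. It also contains an ample class of $Z_i$. The restriction of $q_{Z_i}$ to $N_i$ is therefore nondegenerate of signature $(3,*)$.

The fixed point argument in the next lemma can also be found in [Lei26, Section 7.2].

**Lemma 2.2.** *The group $G$ acts freely on $A$. Put $B=A/G$. There is a positive integer $M$ such that, for all $x_i\in N_i$,*
$$F(x_0+\dots+x_r)=M\int_Bx_0^{\dim B}\cdot\prod_{i=1}^r\Big(\int_{Z_i}x_i^{2m_i}\Big)^{k_i}.\tag{1}$$
*If $x_0\in N(Y)\cap N_0$, then $\int_Bx_0^{\dim B}$ is an integer.*

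*Proof.* The space $H^\bullet(Z,\mathcal O_Z)$ has a basis of monomials in the conjugates of the symplectic forms of the factors. These monomials have even degree, and $G$ permutes them and fixes $1$. So every $g\in G$ has positive holomorphic Lefschetz number on $Z$, and hence a fixed point in $Z$. Since the action on $A\times Z$ is free, so is the action on $A$.

Formula (1) follows by pulling back to $A\times Z$, with $M$ a multinomial coefficient. The map $Y\to B$ is a fibre bundle with simply connected fibre $Z$, which gives an exact sequence
$$0\to H^2(B;\mathbb Z)\to H^2(Y;\mathbb Z)\to H^2(Z;\mathbb Z).$$
The last group is torsion-free. An integral class whose rational class lies in $N_0$ thus comes from $H^2(B;\mathbb Z)$. ∎

### 2.2 Structures on the even cohomology

Let $Y$ be a variety of dimension $2n$ with trivial canonical bundle. We consider the polarizable Hodge structure of weight zero
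$$V(Y)=\bigoplus_pH^{2p}(Y;\mathbb Q)(p).$$
It carries the following structures.

- The Mukai pairing $\langle x,y\rangle=\sum_p(-1)^p\int_Yx_{2p}\,y$, which is symmetric.
- The lattice $\Lambda(Y)$, the image of $K^0_{\rm top}(Y)$ under $v(\xi)=\operatorname{ch}(\xi)\sqrt{\operatorname{td}(Y)}$.
- The space $\mathfrak t(Y)\subseteq\operatorname{End}V(Y)_{\mathbb C}$ of mutually commuting operators given by contraction with elements of $H^2(\mathcal O_Y)\oplus H^1(T_Y)\oplus H^0(\wedge^2T_Y)$.
- The LLV algebra $\mathfrak g(Y)\subseteq\operatorname{End}V(Y)$.

To define the last one, let $h$ act on $H^{2p}$ by $2p-2n$, and let $e_x$ be multiplication by $x\in H^2(Y;\mathbb Q)$. Then $\mathfrak g(Y)$ is generated by the $\mathfrak{sl}_2$-triples $(e_x,h,f_x)$ for the classes $x$ with the hard Lefschetz property. It is semisimple [LL97, (1.9)], and it is graded by $\operatorname{ad}h$.

**Lemma 2.3** (Leijnse [Lei26, Chapter 3]). *If $Y$ is symplectic, then $\mathfrak g(Y)=\mathfrak g_{-2}\oplus\mathfrak g_0\oplus\mathfrak g_2$, and $\mathfrak g_2=\{e_x:x\in H^2(Y;\mathbb Q)\}$.*

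*Proof.* We recall the argument. The statement holds for abelian and hyperkähler varieties [LL97, Ver96]. It holds for $A\times Z$ because the LLV algebra of this product is the product of the LLV algebras of the factors.

Consider the classes $x\in H^2(Y;\mathbb Q)$ whose pullback to $A\times Z$ has the hard Lefschetz property. Their triples on $A\times Z$ are $G$-invariant and restrict to their triples on $Y$. These classes are Zariski dense and $f_x$ depends rationally on $x$, so the restricted triples generate $\mathfrak g(Y)$. Thus $\mathfrak g(Y)$ is a graded quotient of a graded subalgebra of $\mathfrak g(A\times Z)^G$, and it contains every $e_x$. ∎

A partner of a symplectic variety $X$ has the same dimension as $X$ and trivial canonical bundle [Huy06, Proposition 4.1]. We will use the following known facts.

**Theorem 2.4.** *Let $X$ be symplectic and let $\Phi\colon D^b(X)\to D^b(Y)$ be an equivalence. The induced map $\Phi^H\colon V(X)\to V(Y)$ has the following properties.*

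1. *It is an isomorphism of Hodge structures and an isometry* [Huy06, Section 5.2].
2. *It maps $\Lambda(X)$ onto $\Lambda(Y)$* [AT14, Section 2].
3. *It conjugates $\mathfrak t(X)$ onto $\mathfrak t(Y)$* [CRV12, Theorem 1.4], [MS09, Theorem 1.2].
4. *If $Y$ is symplectic, it conjugates $\mathfrak g(X)$ onto $\mathfrak g(Y)$* [Tae23, Theorem A].

### 2.3 Hyperbolic lattices

Let $S$ be a lattice with a rational quadratic form $q$ of signature $(1,*)$, and let $\mathcal C$ be a component of $\{q>0\}\subseteq S_{\mathbb R}$. Put $S^\vee=\{w\in S_{\mathbb Q}:q(w,S)\subseteq\mathbb Z\}$. For $K>0$, a *$K$-wall* is a hyperplane $w^\perp$ with $w\in S^\vee$ and $-K\le q(w)<0$. The next lemma is a standard ingredient in work on the cone conjecture; compare [MY15].

**Lemma 2.5.** *Let $\Gamma$ have finite index in the group of isometries of $S$ preserving $\mathcal C$, and let $K>0$. There is a finite set $\mathcal A\subseteq S\cap\mathcal C$ such that every nonempty open subset of $\mathcal C$ contains a point joined to a point of $\Gamma\mathcal A$ by a segment meeting no $K$-wall.*

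*Proof.* By reduction theory [AMRT, Chapter II], there is a cone $\Pi$, spanned by finitely many vectors of $S\cap\overline{\mathcal C}$, whose $\Gamma$-translates cover $\mathcal C$. We claim that only finitely many $K$-walls meet its interior.

If $w^\perp$ does, there are generators $x,y$ of $\Pi$ such that $\alpha=q(w,x)$ and $\beta=-q(w,y)$ are positive integers. The vectors $x,y$ span a plane of signature $(1,1)$. The projection $w'$ of $w$ to this plane satisfies
$$-K\le q(w)\le q(w')=-\frac{q(y)\alpha^2+2q(x,y)\alpha\beta+q(x)\beta^2}{q(x,y)^2-q(x)q(y)}.$$
Here $q(x),q(y)\ge0$, while $q(x,y)$ and the denominator are positive. So $\alpha\beta$ is bounded, and $w'$ lies in a finite set. Moreover, $w-w'$ lies in the negative definite complement of the plane and has square at least $-K$. Hence $w$ lies in a bounded subset of $S^\vee$, which proves the claim.

The $K$-walls thus cut the interior of $\Pi$ into finitely many open convex cones. Let $\mathcal A$ contain an integral point of each. The group $\Gamma$ permutes the $K$-walls, and the translates of these cones cover $\mathcal C$ up to a set of measure zero. The lemma follows. ∎

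## 3. Partners of a symplectic variety are symplectic

In this section we prove the first assertion of Theorem 1.3. We express the existence of a symplectic form in terms of $\mathfrak t(Y)$ and the Hodge star operator, and then compare the star operators of two partners.

Let $Y$ have dimension $2n$ and trivial canonical bundle. The triple $(e,h,f)$ of a Kähler class $\omega$ gives an action of $\mathrm{SL}_2(\mathbb R)$ on $V(Y)_{\mathbb R}$. Let $w$ be the action of $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, let $C$ act on $H^{p,q}$ by $i^{p-q}$, and put $J_Y=Cw$. Weil's formula for the Hodge star [Wei58] reads $*y=(-1)^pJ_Yy$ for $y\in H^{2p}$. Therefore $J_Y$ is an involution, and the form $\langle x,J_Yy\rangle$ is symmetric and positive definite.

**Lemma 3.1.** *Conjugation by $J_Y$ preserves $\mathfrak t(Y)$. The variety $Y$ is symplectic if and only if some $a\in\mathfrak t(Y)$ commutes with $J_Y$ and satisfies $a^{2n}\ne0$.*

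*Proof.* Contraction with a volume form shows that the three summands defining $\mathfrak t=\mathfrak t(Y)$ act faithfully. They are the eigenspaces $\mathfrak t_2,\mathfrak t_0,\mathfrak t_{-2}$ of $\operatorname{ad}h$. Since $\omega_Y$ is trivial, we have $\dim\mathfrak t_{-2}=h^{2n-2,0}=h^{0,2}=\dim\mathfrak t_2$.

On Dolbeault forms, the commutator of $e$ with contraction by a vector field $u$ is, up to sign, multiplication by the $(0,1)$-form $\iota_u\omega$. It follows that $\operatorname{ad}e$ preserves $\mathfrak t$. By $\mathfrak{sl}_2$-theory in $\operatorname{End}V(Y)_{\mathbb C}$, the map $(\operatorname{ad}e)^2\colon\mathfrak t_{-2}\to\mathfrak t_2$ is injective, so it is bijective. Hence $\mathfrak t$ has a Lefschetz decomposition and is an $\mathfrak{sl}_2$-submodule.

Conjugation by $C$ is $-1$ on $\mathfrak t$. In $\mathrm{SL}_2(\mathbb C)$, the matrix defining $w$ is conjugate to $\operatorname{diag}(i,-i)$, which acts by $-1$ on $\mathfrak t_{\pm2}$ and trivially on $\mathfrak t_0$. So $J_Y$ normalizes $\mathfrak t$, and its centralizer in $\mathfrak t$ is conjugate to $\mathfrak t_2\oplus\mathfrak t_{-2}$.

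For $a_\pm\in\mathfrak t_{\pm2}$ we have $a_\pm^{n+1}=0$, and therefore
$$(a_++a_-)^{2n}=\binom{2n}{n}a_+^na_-^n.$$
If this is nonzero, the $n$-th power of the bivector $a_-$ is a nonzero section of the trivial bundle $\wedge^{2n}T_Y$. Then $a_-$ is everywhere nondegenerate, and its inverse is a symplectic form. Conversely, if $\sigma$ is a symplectic form, take $a_+=\bar\sigma$ and $a_-=\sigma^{-1}$. Then $a_+^na_-^n$ sends $\sigma^n$ to a nonzero multiple of $\bar\sigma^n$. ∎

**Proposition 3.2.** *Every Fourier–Mukai partner $Y$ of a symplectic variety $X$ is symplectic.*

*Proof.* Identify $V(X)$ with $V(Y)$ by $\Phi^H$. By Theorem 2.4, this identifies the Mukai pairings, and it identifies $\mathfrak t(X)$ and $\mathfrak t(Y)$ with one space $\mathfrak t$. We now use the usual argument for the conjugacy of Cartan involutions.

The operator $P=J_XJ_Y$ is self-adjoint and positive definite for the form $\langle x,J_Xy\rangle$. Let $P^{1/2}$ be its positive square root. Conjugation by $P$ preserves $\mathfrak t$ and is diagonalizable with positive eigenvalues. Conjugation by $P^{1/2}$ is a polynomial in it, so it also preserves $\mathfrak t$.

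From $J_XPJ_X=P^{-1}$ we get $J_XP^{1/2}J_X=P^{-1/2}$. Hence
$$P^{1/2}J_YP^{-1/2}=P^{1/2}J_XP^{1/2}=J_X.$$
The criterion of Lemma 3.1 holds for $X$, so it holds for $Y$. ∎

## 4. The intersection lattice of a partner

We now complete the proof of Theorem 1.3. For a symplectic variety $Y$, put $W^p(Y)=\bigoplus_{j\ge p}H^{2j}(Y;\mathbb Q)$. We first show that this filtration, together with the derived invariants of Theorem 2.4, determines $N(Y)$.

**Lemma 4.1.** *Let $Y$ and $Y'$ be symplectic varieties of dimension $2n$. Suppose there is an isomorphism of Hodge structures $u\colon V(Y)\to V(Y')$ that identifies the lattices $\Lambda$, the Lie algebras $\mathfrak g$ and the filtrations $W^\bullet$. Then $N(Y)\cong N(Y')$.*

*Proof.* By Lemma 2.3, the elements of $\mathfrak g(Y)$ that map $W^p$ into $W^{p+1}$ for every $p$ are exactly the operators $e_x$. We obtain an isomorphism of Hodge structures $\varphi\colon H^2(Y;\mathbb Q)\to H^2(Y';\mathbb Q)$ with $ue_xu^{-1}=e_{\varphi(x)}$.

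A class $x$ is integral if and only if $\exp(e_x)$ preserves $\Lambda(Y)$. Indeed, if $x$ is integral, then $\exp(e_x)$ is induced by tensoring with a topological line bundle. Conversely, if $\exp(e_x)v(\mathcal O_Y)=v(\xi)$, then $\operatorname{ch}(\xi)=\exp(x)$, and so $x=c_1(\xi)$. Thus $\varphi$ identifies the integral lattices.

The projection $\operatorname{rk}\colon V(Y)\to V(Y)/W^1=\mathbb Q$ maps $\Lambda(Y)$ onto $\mathbb Z$. Also $\Lambda(Y)\cap W^{2n}=\mathbb Z[\mathrm{pt}]$, because $\int_Y\operatorname{ch}(\xi)\operatorname{td}(Y)$ is an integer for every $\xi\in K^0_{\rm top}(Y)$. So $u$ preserves both $\operatorname{rk}$ and $[\mathrm{pt}]$ up to sign. The identity
$$e_x^{2n}(y)=F(x)\operatorname{rk}(y)\,[\mathrm{pt}]$$
now gives $F'\circ\varphi=\pm F$, where $F'$ is the polynomial of $Y'$. On either variety, the polynomial is nonnegative on $\sigma+\bar\sigma$ for every holomorphic $2$-form $\sigma$, and positive if $\sigma$ is symplectic. Hence the sign is $+$. ∎

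Fix a symplectic variety $X$ of dimension $2n$, and write $V$, $\Lambda$, $\mathfrak g$ for $V(X)$, $\Lambda(X)$, $\mathfrak g(X)$. Let $\mathbf G\subseteq\mathrm{GL}(V)$ be the connected semisimple group over $\mathbb Q$ with Lie algebra $\mathfrak g$. Let $\mathbf H\subseteq\mathrm{GL}(V)$ be the Hodge group, which is reductive since $V$ is polarizable.

The circle defining the Hodge structure acts by graded ring automorphisms, so $\mathbf H$ normalizes $\mathbf G$. Let $\mathbf M$ be the identity component of the centralizer of $\mathbf H$ in $\mathbf G$. It is reductive, being the identity component of the fixed group of a reductive group acting on a reductive group in characteristic zero [Ric82]. The group
$$\Gamma_X=\{\gamma\in\mathbf M(\mathbb Q):\gamma\Lambda=\Lambda\}$$
is arithmetic. It preserves $\Lambda$, $\mathfrak g$ and the Hodge structure.

**Proposition 4.2.** *As $\Phi\colon D^b(X)\to D^b(Y)$ runs over all equivalences with all partners $Y$, the filtrations $(\Phi^H)^{-1}W^\bullet(Y)$ of $V$ lie in finitely many $\Gamma_X$-orbits.*

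*Proof.* The variety $Y$ is symplectic by Proposition 3.2. By Theorem 2.4, its grading operator becomes an element of $\mathfrak g$ that is also an endomorphism of the Hodge structure $V$. It therefore lies in $\operatorname{Lie}\mathbf M$. It follows that the cocharacter $\mu_\Phi$ of $\mathrm{GL}(V)$ with weight $2p-2n$ on $(\Phi^H)^{-1}H^{2p}(Y;\mathbb Q)$ factors through $\mathbf M$. Our filtration is the weight filtration of $\mu_\Phi$.

All maximal $\mathbb Q$-split tori of $\mathbf M$ are conjugate under $\mathbf M(\mathbb Q)$ [Bor91, Theorem 20.9]. One such torus has only finitely many cocharacters whose weights on the faithful representation $V$ lie in $[-2n,2n]$. Hence the $\mu_\Phi$ lie in the $\mathbf M(\mathbb Q)$-conjugacy classes of finitely many cocharacters $\mu_1,\dots,\mu_s$.

The stabilizer in $\mathbf M$ of the weight filtration of $\mu_j$ is a parabolic $\mathbb Q$-subgroup $\mathbf P_j$. By Borel's theorem [Bor69, Proposition 15.6], each set $\Gamma_X\backslash\mathbf M(\mathbb Q)/\mathbf P_j(\mathbb Q)$ is finite. ∎

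*Proof of Theorem 1.3.* The partners are symplectic by Proposition 3.2. Suppose that $\gamma\in\Gamma_X$ carries the filtration of $(Y,\Phi)$ to that of $(Y',\Phi')$. Then Lemma 4.1 applies to $u=\Phi'^H\gamma(\Phi^H)^{-1}$ and gives $N(Y)\cong N(Y')$. The theorem follows from Proposition 4.2. ∎

## 5. Construction of a bounded polarization

The aim of this section is the following result.

**Theorem 5.1.** *Let $N$ be the intersection lattice of a symplectic variety. There is a finite set $\mathcal A\subseteq N$ such that every symplectic variety $Y$ with $N(Y)\cong N$ admits an isomorphism $N\to N(Y)$ sending an element of $\mathcal A$ to an ample class.*

### 5.1 Walls of a hyperkähler factor

We recall three results. The first two hold for hyperkähler manifolds that need not be projective. They concern the *MBM classes* of Amerik and Verbitsky, which are certain rational $(1,1)$-classes of negative square.

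- **(a)** The Kähler cone is a connected component of the complement, in the positive cone, of the hyperplanes $\delta^\perp$ with $\delta$ an MBM class [AV15, Theorem 1.19].
- **(b)** An MBM class is MBM on every deformation on which it has type $(1,1)$ [AV15, Theorem 1.17].
- **(c)** Let $\mathcal V$ be a component of the moduli space of polarized hyperkähler varieties with $b_2\geq4$. Let $\Omega$ be its connected period domain and $\Gamma$ its polarized monodromy group. Then $\Gamma$ is arithmetic, and the period map embeds $\mathcal V$ as a Zariski open subset of the quasi-projective variety $\Gamma\backslash\Omega$ [Mar11, Theorem 1.10].

We also use the theorem of Kollár and Matsusaka [KM83], which implies that polarized varieties with trivial canonical bundle, of fixed dimension and bounded degree, form a bounded family. The first step of the next proof is taken from [Huy03].

**Proposition 5.2.** *For all $n$ and $D$ there is a constant $K$ with the following property. Let $Z$ be a hyperkähler variety of dimension $2m\le2n$. Let $t\in H^2(Z;\mathbb Z)$ satisfy $q_Z(t)>0$ and $\int_Zt^{2m}\le D$. Then $q_Z(t)\le K$, and every primitive integral MBM class $\delta$ on $Z$ orthogonal to $t$ satisfies $q_Z(\delta)\ge-K$.*

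Note that $t$ is not required to have type $(1,1)$.

*Proof.* The divisibility of $t$ in $H^2(Z;\mathbb Z)$ is at most $D$, so we may assume that $t$ is primitive. Mark $Z$ by the lattice $H=H^2(Z;\mathbb Z)$, and let $\mathfrak M$ be the component of the moduli space of marked hyperkähler manifolds that contains it.

By surjectivity of the period map, some $Z'\in\mathfrak M$ has Picard group $\mathbb Zt$. Its Kähler cone equals its positive cone [Huy99], [Mar11, Theorem 2.2]. After changing the sign of $t$ if necessary, $t$ is therefore ample on $Z'$. By Kollár–Matsusaka, $(Z',t)$ lies in one of finitely many components $\mathcal V$ of moduli spaces of polarized varieties. The number $q_Z(t)$ depends only on $\mathcal V$, which proves the first bound.

Let $\Delta\subseteq H$ be the set of primitive classes that are MBM on some member of $\mathfrak M$. It is invariant under monodromy, and the isomorphism class of $(H,t,\Delta)$ depends only on $\mathcal V$. It thus suffices to show that the squares of the elements of $\Delta\cap t^\perp$ are bounded. This set is empty if $b_2=3$, so assume $b_2\ge4$.

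For $\delta\in\Delta\cap t^\perp$, the image of $\Omega\cap\delta^\perp$ in $\Gamma\backslash\Omega$ is a Heegner divisor $E_\delta$, an irreducible algebraic hypersurface. It is disjoint from $\mathcal V$. Otherwise, by (b), some polarized variety in $\mathcal V$ would have an MBM class orthogonal to its polarization, contradicting (a). By (c), the complement of $\mathcal V$ is a proper Zariski closed subset, so there are only finitely many divisors $E_\delta$.

Suppose that $E_\delta=E_{\delta'}$. Then $\Omega\cap\delta^\perp$ is covered by countably many sets $\Omega\cap(\gamma\delta')^\perp$ with $\gamma\in\Gamma$, so it equals one of them. The real and imaginary parts of the points of $\Omega\cap\delta^\perp$ span $\{t,\delta\}^\perp$. Hence $\delta=\pm\gamma\delta'$. So $\Delta\cap t^\perp$ consists of finitely many $\Gamma$-orbits, and $\Gamma$ acts by isometries. ∎

### 5.2 Decomposing the intersection lattice

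Fix $N$ as in Theorem 5.1, with polynomial $F$ of degree $2n$. Let $S\subseteq N$ be the subgroup of Hodge classes. A *marked variety* is a symplectic variety $Y$ with an isomorphism $N\cong N(Y)$. Its *type* consists of the following data:

- the decomposition $N_{\mathbb Q}=N_0\oplus\dots\oplus N_r$ of Setup 2.1;
- for each $i\ge1$, the form $q_{Z_i}|_{N_i}$, up to a positive scalar;
- the connected component $\mathcal C$ of $\{x\in S_{\mathbb R}:F(x)\ne0\}$ that contains the ample cone.

**Lemma 5.3.** *Only finitely many types occur.*

*Proof.* For a polynomial $P$ on $N_{\mathbb Q}$, put $\operatorname{rad}P=\{y:P(x+y)=P(x)\text{ for all }x\}$. If $y\in\operatorname{rad}F$, then $\int_Yyx^{2n-1}=0$ for all $x$. Differentiating at an ample class $\omega$ gives $\int_Yyz\omega^{2n-2}=0$ for all $z$, so $y=0$ by the hard Lefschetz theorem. Thus $\operatorname{rad}F=0$.

For $i\ge1$, let $P_i$ be the form $q_{Z_i}$ composed with the projection to $N_i$. It has rank at least $3$, so it is irreducible. By (1), we have $F=P_i^{k_im_i}R_i$, where $R_i$ depends only on the other components and hence is prime to $P_i$.

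We have $\operatorname{rad}P_i=\bigoplus_{l\ne i}N_l$ and $N_i\subseteq\operatorname{rad}R_i$. Since $\operatorname{rad}P_i\cap\operatorname{rad}R_i\subseteq\operatorname{rad}F=0$, we obtain
$$N_i=\operatorname{rad}R_i,\qquad N_0=\bigcap_{i\ge1}\operatorname{rad}P_i.$$
So the decomposition, and the forms up to scalars, are determined by a choice among the finitely many irreducible factors of $F$. Finally, a semialgebraic set has finitely many connected components. ∎

### 5.3 Proof of Theorem 5.1

By Lemma 5.3, it suffices to treat marked varieties of one type. We first make some choices that depend only on this type.

Put $S_i=S\cap N_i$. For $i\ge1$, fix a rational form $q_i$ on $N_i$ in the given positive proportionality class. It has signature $(1,*)$ on $S_i$. By (1), we have $\mathcal C=\mathcal C_0\times\dots\times\mathcal C_r$, where $\mathcal C_i$ is a component of $\{q_i>0\}\subseteq S_{i,\mathbb R}$ for $i\geq 1$.

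For any marked variety of our type, all classes in $\mathcal C_0$ are ample on $A$. Indeed, a path of nondegenerate Hermitian forms that starts at a positive definite form stays positive definite. Choose $a_0\in S_0\cap\mathcal C_0$, with $a_0=0$ if $N_0=0$.

For $i\ge1$, the orthogonal complement of $S_i$ in $N_i$ is a rational subspace whose real span contains the real part of a symplectic form. So we can choose $t_i\in N\cap N_i$ orthogonal to $S_i$ with $q_i(t_i)>0$. Put $D=F(a_0+t_1+\dots+t_r)$, and let $K$ be the constant of Proposition 5.2 for $n$ and $D$.

**Step 1: bounding the walls.** Let $Y$ be a marked variety of our type. Evaluate (1) at $a_0+t_1+\dots+t_r$. By Lemma 2.2, every factor on the right is a positive integer. Hence
$$\int_{Z_i}t_i^{2m_i}\le D\qquad(1\le i\le r).$$
Write $q_{Z_i}|_{N_i}=c\,q_i$. Proposition 5.2 gives $q_{Z_i}(t_i)\le K$, so $0<c\le K/q_i(t_i)$.

Let $\delta$ be a primitive integral MBM class on $Z_i$ such that $\delta^\perp$ meets $\mathcal C_i$. Let $\bar\delta\in S_{i,\mathbb Q}$ be its average over $G_i$. Since $t_i$ is invariant, $q_{Z_i}(t_i,\delta)=q_{Z_i}(t_i,\bar\delta)=0$. Proposition 5.2 therefore gives $q_{Z_i}(\delta)\ge-K$.

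The $(1,1)$-class $\delta-\bar\delta$ is orthogonal to all invariant classes, including $\bar\delta$ and an ample class. So $q_{Z_i}(\bar\delta)\ge q_{Z_i}(\delta)$. Moreover, $\bar\delta\neq0$, because $\delta$ is not orthogonal to an ample class. As $\bar\delta$ is orthogonal to a vector of $\mathcal C_i$, its square is negative.

Put $w=c\,\bar\delta$. For $x\in S_i$ we have $q_i(w,x)=q_{Z_i}(\delta,x)\in\mathbb Z$. Also
$$0>q_i(w)=c\,q_{Z_i}(\bar\delta)\ge-K_i,\qquad\text{where }K_i=K^2/q_i(t_i).$$
Thus every MBM hyperplane of $Z_i$ that meets $\mathcal C_i$ cuts out a $K_i$-wall of $(S_i,q_i)$. The constant $K_i$ does not depend on $Y$.

**Step 2: choosing the polarization.** Extend each isometry of $S_i$ preserving $\mathcal C_i$ to $N_{\mathbb Q}$, by the identity on $S_i^\perp\subseteq N_i$ and on all $N_l$ with $l\ne i$. The extension preserves the Hodge structure, and it preserves $F$ by (1). The isometries whose extension preserves $N$ form a subgroup $\Gamma_i$ of finite index.

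Let $\mathcal A_i$ be the finite set given by Lemma 2.5 for $S_i$, $\Gamma_i$ and $K_i$. Define
$$\mathcal A=a_0+\mathcal A_1+\dots+\mathcal A_r.$$

Again let $Y$ be a marked variety of our type. The classes in $\mathcal C_i$ that are ample on $Z_i$ form a nonempty open set. By Lemma 2.5, one of them is joined to a point $\gamma_ia_i$, with $\gamma_i\in\Gamma_i$ and $a_i\in\mathcal A_i$, by a segment meeting no $K_i$-wall. By Step 1 and (a), the class $\gamma_ia_i$ is ample on $Z_i$.

The product $\gamma=\gamma_1\cdots\gamma_r$ is an automorphism of the intersection lattice $N$, and
$$\gamma(a_0+a_1+\dots+a_r)=a_0+\gamma_1a_1+\dots+\gamma_ra_r.$$
The pullback of this class to $A\times Z$ is a sum of ample classes on the factors, so the class is ample on $Y$. Composing the marking with $\gamma$ finishes the proof. ∎

## 6. Finishing the proof

It remains to see that a polarized intersection lattice determines a symplectic variety up to finite ambiguity. We use the following theorem of Cattani, Deligne and Kaplan [CDK95, Theorem 1.1]. For a polarized integral variation of Hodge structure of weight zero on a smooth quasi-projective variety $T$, the integral Hodge classes of bounded square form an algebraic variety that is finite over $T$.

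**Proposition 6.1.** *Fix $N$ and $a\in N$. Up to isomorphism, only finitely many symplectic varieties $Y$ admit an isomorphism $N\to N(Y)$ sending $a$ to an ample class.*

*Proof.* These polarized varieties have dimension $2n$ and degree $F(a)$. Replace $a$ by a fixed multiple. By Kollár–Matsusaka, they then all occur in one smooth projective family $\mathcal Y\to T$ with a relatively ample line bundle $\mathcal L$, where $T$ has finite type. After stratifying, we may take $T$ smooth and quasi-projective. We discard the components without a symplectic fibre, so that $c_1(\mathcal Y_s)\cdot\mathcal L_s^{2n-1}=0$ for all $s\in T$.

Let $\Sigma$ be the set of $s\in T$ for which there is an isomorphism of intersection lattices $u\colon N\to N(\mathcal Y_s)$ with $u(a)=c_1(\mathcal L_s)$. Every fibre over $\Sigma$ is symplectic. Indeed, the existence of $u$ gives a holomorphic $2$-form $\sigma$ with $\sigma^n\ne0$. The divisor of $\sigma^n$ has degree zero, so it is empty.

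The Hodge–Riemann form of an ample class, with its sign changed on the line spanned by that class, polarizes $H^2$. It is determined by the class and the intersection polynomial. So the maps $u$ are isometries. In particular, they are integral Hodge classes of one fixed square in the polarized variation $\operatorname{Hom}(N,H^2(\mathcal Y_s))$.

Being an isomorphism of lattices that preserves $F$ and the polarization is a locally constant condition on such classes. By the theorem of Cattani, Deligne and Kaplan, $\Sigma$ is therefore Zariski closed. Stratifying $\Sigma$, we may assume that $T=\Sigma$ and that $T$ is smooth.

On a contractible open subset of $T$, there are countably many flat isomorphisms from $N$ to $H^2(\mathcal Y_s;\mathbb Z)/\text{torsion}$. The closed analytic loci on which they preserve the Hodge structure cover this open set, so one of these loci is the whole set. Hence the period map is locally constant.

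The derivative of the period map in a direction $\tau$ sends a symplectic form $\sigma$ to its contraction with the Kodaira–Spencer class of $\tau$. Contraction with $\sigma$ is an isomorphism $H^1(T_{\mathcal Y_s})\cong H^{1,1}(\mathcal Y_s)$. So the Kodaira–Spencer map vanishes identically, and $h^1(T_{\mathcal Y_s})$ is locally constant. By [KS58], the family is analytically locally trivial. Since $T$ has finitely many connected components, the proposition follows. ∎

*Proof of Theorem 1.4.* Apply Proposition 6.1 to each element of the finite set $\mathcal A$ from Theorem 5.1. ∎

*Proof of Theorem 1.2.* By Theorem 1.3, the partners of $X$ are symplectic and have finitely many intersection lattices. By Theorem 1.4, each of these lattices belongs to finitely many partners. ∎

**Remark 6.2.** Birational hyperkähler varieties have isomorphic intersection lattices [Huy99]. Theorem 1.4 therefore also shows that a hyperkähler variety has finitely many birational hyperkähler models up to isomorphism, with no restriction on $b_2$. For $b_2\ge5$ this is known by [MY15, AV20].

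## 7. Enriques manifolds

An *Enriques manifold* is a variety that is not simply connected and whose universal cover is hyperkähler. Its canonical bundle is torsion, and the universal cover is the canonical cover [OS11].

**Corollary 7.1.** *An Enriques manifold has only finitely many Fourier–Mukai partners.*

*Proof.* Let $Y$ be a partner of the Enriques manifold $X$. The canonical bundles of $X$ and $Y$ have the same order [Huy06, Proposition 4.1], and the canonical covers $\widetilde X$ and $\widetilde Y$ are derived equivalent [BM17, Theorem 4.5]. So $\widetilde Y$ is hyperkähler [HN11, Theorem 0.4], and it lies in a finite set of isomorphism classes by Theorem 1.2. The variety $Y$ is the quotient of $\widetilde Y$ by a finite group of automorphisms. By [CF19], the automorphism group of a hyperkähler variety has finitely many conjugacy classes of finite subgroups. ∎

### Epilogue

Our argument does not reach varieties with a strict Calabi–Yau factor of dimension at least three. Theorem 2.4(4) and Lemma 2.3 are not available for them, and we do not know how to recover the cup product on $H^2$ from a cusp. In particular, we leave Conjecture 1.1 open for Calabi–Yau threefolds.

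## References

- [Abu26] R. Abuaf, *Derived invariance of holomorphic two-forms and homological motives of stably holomorphically symplectic varieties*, arXiv:2611.11708.
- [AMRT] A. Ash, D. Mumford, M. Rapoport, Y.-S. Tai, *Smooth compactifications of locally symmetric varieties*, 2nd ed., Cambridge, 2010.
- [AnT09] M. Anel, B. Toën, *Dénombrabilité des classes d'équivalences dérivées de variétés algébriques*, J. Algebraic Geom. 18 (2009).
- [AT14] N. Addington, R. Thomas, *Hodge theory and derived categories of cubic fourfolds*, Duke Math. J. 163 (2014).
- [AV15] E. Amerik, M. Verbitsky, *Rational curves on hyperkähler manifolds*, IMRN (2015).
- [AV20] E. Amerik, M. Verbitsky, *Collections of orbits of hyperplane type in homogeneous spaces, homogeneous dynamics, and hyperkähler geometry*, IMRN (2020).
- [Bea83a] A. Beauville, *Variétés kählériennes dont la première classe de Chern est nulle*, J. Differential Geom. 18 (1983).
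- [Bea83b] A. Beauville, *Some remarks on Kähler manifolds with $c_1=0$*, Progr. Math. 39 (1983).
- [Bec23] T. Beckmann, *Derived categories of hyper-Kähler manifolds: extended Mukai vector and integral structure*, Compos. Math. 159 (2023).
- [BM01] T. Bridgeland, A. Maciocia, *Complex surfaces with equivalent derived categories*, Math. Z. 236 (2001).
- [BM17] T. Bridgeland, A. Maciocia, *Fourier–Mukai transforms for quotient varieties*, J. Geom. Phys. 122 (2017).
- [BO01] A. Bondal, D. Orlov, *Reconstruction of a variety from the derived category and groups of autoequivalences*, Compos. Math. 125 (2001).
- [Bor69] A. Borel, *Introduction aux groupes arithmétiques*, Hermann, 1969.
- [Bor91] A. Borel, *Linear algebraic groups*, 2nd ed., Springer, 1991.
- [CDK95] E. Cattani, P. Deligne, A. Kaplan, *On the locus of Hodge classes*, J. Amer. Math. Soc. 8 (1995).
- [CF19] A. Cattaneo, L. Fu, *Finiteness of Klein actions and real structures on compact hyperkähler manifolds*, Math. Ann. 375 (2019).
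- [CRV12] D. Calaque, C. Rossi, M. Van den Bergh, *Căldăraru's conjecture and Tsygan's formality*, Ann. of Math. 176 (2012).
- [Fav12] D. Favero, *Reconstruction and finiteness results for Fourier–Mukai partners*, Adv. Math. 230 (2012).
- [HN11] D. Huybrechts, M. Nieper-Wisskirchen, *Remarks on derived equivalences of Ricci-flat manifolds*, Math. Z. 267 (2011).
- [Huy99] D. Huybrechts, *Compact hyperkähler manifolds: basic results*, Invent. Math. 135 (1999); erratum, 152 (2003).
- [Huy03] D. Huybrechts, *Finiteness results for compact hyperkähler manifolds*, J. Reine Angew. Math. 558 (2003).
- [Huy06] D. Huybrechts, *Fourier–Mukai transforms in algebraic geometry*, Oxford, 2006.
- [Kaw02] Y. Kawamata, *D-equivalence and K-equivalence*, J. Differential Geom. 61 (2002).
- [KM83] J. Kollár, T. Matsusaka, *Riemann–Roch type inequalities*, Amer. J. Math. 105 (1983).
- [KS58] K. Kodaira, D. Spencer, *On deformations of complex analytic structures I, II*, Ann. of Math. 67 (1958).
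- [Lei26] D. Leijnse, *Varieties admitting a holomorphic symplectic form: LLV algebras and derived equivalences*, arXiv:2605.26398.
- [Les15] J. Lesieutre, *Derived-equivalent rational threefolds*, IMRN (2015).
- [LL97] E. Looijenga, V. Lunts, *A Lie algebra attached to a projective variety*, Invent. Math. 129 (1997).
- [Ma09] S. Ma, *Fourier–Mukai partners of a K3 surface and the cusps of its Kähler moduli*, Internat. J. Math. 20 (2009).
- [Mar11] E. Markman, *A survey of Torelli and monodromy results for holomorphic-symplectic varieties*, in Complex and Differential Geometry, Springer, 2011.
- [MS09] E. Macrì, P. Stellari, *Infinitesimal derived Torelli theorem for K3 surfaces*, IMRN (2009).
- [Muk81] S. Mukai, *Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves*, Nagoya Math. J. 81 (1981).
- [MY15] E. Markman, K. Yoshioka, *A proof of the Kawamata–Morrison cone conjecture for holomorphic symplectic varieties of $K3^{[n]}$ or generalized Kummer deformation type*, IMRN (2015).
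- [Orl02] D. Orlov, *Derived categories of coherent sheaves on abelian varieties and equivalences between them*, Izv. Math. 66 (2002).
- [OS11] K. Oguiso, S. Schröer, *Enriques manifolds*, J. Reine Angew. Math. 661 (2011).
- [Ric82] R. Richardson, *On orbits of algebraic groups and Lie groups*, Bull. Austral. Math. Soc. 25 (1982).
- [Tae23] L. Taelman, *Derived equivalences of hyperkähler varieties*, Geom. Topol. 27 (2023).
- [Ver96] M. Verbitsky, *Cohomology of compact hyperkähler manifolds and its applications*, Geom. Funct. Anal. 6 (1996).
- [Wei58] A. Weil, *Introduction à l'étude des variétés kählériennes*, Hermann, 1958.
- [Yan25] Y. Yang, *Derived categories of generalized Kummer varieties: extended Mukai vector*, arXiv:2510.16279.
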